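\documentclass[11pt]{article}
\usepackage[margin=1.125in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[small]{caption}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Cout}{\mathcal{C}_{\mathrm{out}}}
\newcommand{\Enc}{\mathrm{Enc}}
\newcommand{\List}{\mathrm{List}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\title{Explicit Binary Erasure List-decodable Codes\\ of Near-optimal Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

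\begin{document}
\maketitle

\begin{abstract}
We construct explicit binary codes of rate $\eps^{1+o(1)}$ that are list-decodable from a $1-\eps$ fraction of adversarial erasures. The best possible rate is $\eps$. More precisely, for every constant $\eps>0$ and every integer $t\ge1$, our codes have rate $\eps^{1+1/t}/(2^{O(t)}\log(1/\eps))$ and list size $2^{O(t)}\log(1/\eps)$, and they have a randomized near-linear-time decoder. For fixed $t$, the list size is optimal up to a constant factor. For constant $\eps$, earlier explicit constructions had rate about $\eps^2$ and list size $\Omega(1/\eps)$.

Each of our codewords is the sum of $t$ concatenated codewords, whose blocks are aligned along the walks of an expander graph. The $t$ summands have geometrically decreasing densities. This stops them from cancelling, however they are correlated, and it lets us decode them one after another.
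\end{abstract}

\section{Introduction}\label{sec:intro}

A \emph{list-decoder} is given a corrupted word and must output every codeword that could have produced it. Over large alphabets, there are now explicit codes that solve this problem at the best possible rate. The first were algebraic~\cite{GR08}, and more recent ones are built from expander graphs~\cite{JMST25,ST25}. Over the binary alphabet much less is known, even when the only corruptions are erasures.

In this work, we study binary codes against a $1-\eps$ fraction of adversarial erasures, where $\eps$ is a small constant. A random code of rate $\Omega(\eps)$ tolerates this many erasures, but explicit constructions have stayed at rate about $\eps^2$ since the work of Guruswami and Indyk~\cite{GI02} and Guruswami~\cite{Gur03}. Ron-Zewi, Wootters and Z\'emor~\cite{RWZ21}, who gave linear-time erasure list-decoders for expander codes, describe matching the random code efficiently as a major open question. Our main contribution is an explicit, efficiently decodable construction of rate $\eps^{1+o(1)}$.

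\paragraph{Erasure list-decoding.}
Let $\cC\subseteq\F_2^n$ be a code, not necessarily linear. Its rate is $(\log_2|\cC|)/n$. A received word is a string $z\in(\F_2\cup\{\bot\})^n$, in which $\bot$ marks an erasure, and its list is
\[
\List_\cC(z):=\{c\in\cC : c_i=z_i\text{ for all $i$ with }z_i\ne\bot\}.
\]
The code is \emph{erasure-list-decodable} from $(1-\eps)n$ erasures with list size $L$ if $|\List_\cC(z)|\le L$ whenever $z$ has at least $\eps n$ unerased symbols. Equivalently, every $L+1$ distinct codewords are all equal on fewer than $\eps n$ coordinates. The optimal parameters are known up to constant factors.

\begin{lemma}[\cite{Gur03}]\label{lem:optimal}
Let $\eps>0$ be a small constant. There exist families of binary codes of rate $\Omega(\eps)$ that are erasure-list-decodable from $(1-\eps)n$ erasures with list size $O(\log(1/\eps))$. Conversely, a family of positive rate that tolerates this many erasures with constant list size $L$ has rate at most $\eps+o(1)$ and has $L=\Omega(\log(1/\eps))$. If the codes are linear, then $L=\Omega(1/\eps)$.
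\end{lemma}

We have two goals: to approach both of these parameters explicitly, and to find the list quickly. Throughout, $\eps$ is fixed while $n$ grows. A family of codes is \emph{explicit} if it has a deterministic $\poly(n)$-time encoder. Running times hide constants that depend on $\eps$ and on the parameter $t$ below. Bounds on rate and list size hide only absolute constants, unless a subscript says otherwise.

\paragraph{Our Results.}
Our main theorem gives a trade-off governed by an integer $t$.

\begin{theorem}\label{thm:main}
There is an absolute constant $c$ so that the following holds. Let $\eps\in(0,1/2]$ and let $t\ge1$ be an integer. Then there is an explicit infinite family of codes $\cC\subseteq\F_2^n$ of rate at least
\[
\frac{\eps^{1+1/t}}{2^{ct}\log(1/\eps)}
\]
that are erasure-list-decodable from $(1-\eps)n$ erasures with list size $2^{ct}\log(1/\eps)$.

Moreover, given $z$ with at most $(1-\eps)n$ erasures, an algorithm \textsc{ListDecode} returns $\List_\cC(z)$. It can be implemented in randomized time $\tilde O(n)$, or in deterministic time $\poly(n)$.
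\end{theorem}

Taking $t=\lceil 2/\gamma\rceil$ and $t=\lceil\sqrt{\log(1/\eps)}\,\rceil$ gives the two cases of most interest.

\begin{corollary}\label{cor:main}
For every $\eps\in(0,1/2]$ there are explicit binary codes, erasure-list-decodable from a $1-\eps$ fraction of erasures in randomized near-linear time, with either of the following parameters:
\begin{enumerate}
\item rate $\Omega_\gamma(\eps^{1+\gamma})$ and list size $O_\gamma(\log(1/\eps))$, for any fixed $\gamma>0$;
\item rate $\eps\cdot2^{-O(\sqrt{\log(1/\eps)})}$ and list size $2^{O(\sqrt{\log(1/\eps)})}$.
\end{enumerate}
\end{corollary}

By Lemma~\ref{lem:optimal}, the exponent of $\eps$ in the second item is optimal. The list size in the first item is optimal up to a constant factor, and is exponentially smaller than that of any linear code. We know of no earlier explicit binary codes of positive rate that achieve either rate $\eps^{2-\Omega(1)}$ or list size $o(1/\eps)$.

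The result can also be read as a construction of dispersers. A function $f:\{0,1\}^k\times[n]\to\{0,1\}$ is a \emph{strong $(h,\eps)$-disperser} if, for every set $X$ of at least $2^h$ inputs, $f(\cdot,i)$ is constant on $X$ for fewer than $\eps n$ seeds $i$. Letting $f(x,i)$ be the $i$'th bit of the encoding of $x$, we obtain the following.

\begin{corollary}\label{cor:disperser}
For all constants $\eps\in(0,1/2]$ and $\gamma>0$, and for infinitely many $k$, there is an explicit strong $(h,\eps)$-disperser with
\[
\log n\le\log k+(1+\gamma)\log(1/\eps)+O_\gamma(1)
\qquad\text{and}\qquad
h\le\log\log(1/\eps)+O_\gamma(1).
\]
\end{corollary}

This should be compared with the lower bounds $\log n\ge\log k+\log(1/\eps)-O(1)$ and $h\ge\log\log(1/\eps)-O(1)$, which hold as $k$ grows (see~\cite{RT00}).

Finally, we note what Theorem~\ref{thm:main} does not do. It misses rate $\Omega(\eps)$ by a factor of $2^{O(\sqrt{\log(1/\eps)})}$. Our codes are nonlinear, so it says nothing about the generalized distances of explicit linear codes. And the constants hidden in the running times are very large.

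\subsection{Technical Overview}\label{sec:overview}

We first recall informally why concatenation gives rate $\eps^2$. An outer code of rate $\beta$ has many codewords that coincide on almost a $\beta$ fraction of the blocks. The adversary may leave just those blocks unerased, which forces $\beta\lesssim\eps$. The adversary may also leave an $\eps$ fraction of every block, and then the blocks can be decoded separately only if the inner rate is at most about $\eps$.

We keep the inner rate near $\eps$, but raise the outer rate to about $\beta=\eps^{1/t}$. To compensate, we form $t$ concatenated encodings of the same outer codeword, which we call \emph{layers}. Each coordinate is associated with a walk $(w_1,\dots,w_t)$ in an expander, and in layer $j$ it belongs to block $w_j$. Fix a list of $L$ outer codewords. Only a $\beta$ fraction of the blocks are degenerate, in the sense that many of the $L$ codewords coincide there. Hence only about a $\beta^t=\eps$ fraction of the coordinates lie in $t$ degenerate blocks. The degree of the expander costs nothing in rate, because the blocks may be as long as we like.

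If we output all $t$ bits at each coordinate, we get a good code over an alphabet of size $2^t$. To get a binary code we add the bits, and the danger is cancellation. At a given coordinate, layer $j$ contributes a vector $u_j\in\F_2^L$, with one entry for each codeword in the list, and we need $u_1+\dots+u_t$ to be nonconstant. With inner codes found by brute force, we can make each $u_j$ look random \emph{on its own} at all but about an $\eps$ fraction of the coordinates. However, the layers cut the coordinates into blocks in different ways, so we learn nothing about how the $u_j$ are related. For example, we cannot exclude that $u_1=u_2$.

Our main idea is to make the sum nonconstant \emph{however} the layers are related. We give layer $j$ density $p_j=2^{-8j}$. Suppose for simplicity that in each block the $L$ symbols are either all equal or all distinct, and let $j$ be the first layer in which they are distinct. The earlier layers contribute constant vectors. The vector $u_j$ has weight about $p_jL$. Each later vector $u_h$ is constant or has weight about $p_hL$, and these weights add up to much less than $p_jL$. So the sum cannot be constant. The price is that an inner code of density $p_j$ carries less information, which costs a factor of $2^{O(t)}$ in the rate.

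We analyze the code twice. The first analysis (Section~\ref{sec:alg}) is algorithmic and gives a large constant list size. The decoder list-decodes the blocks of layer~1, treating the later layers as noise, subtracts the candidates, and moves on to layer~2. The adversary can leave unerased exactly those coordinates where the later layers are nonzero. But only a few symbols are unusually dense on the unerased part of a block, so the decoder can find these first and subtract them as well. The second analysis (Section~\ref{sec:final}) gives the final list size. It follows the argument above, and handles partly degenerate blocks by absorbing their repeated symbols into a subspace of small dimension.

\subsection{Related Work}\label{sec:related}

\paragraph{Work on erasure list-decoding.}
Guruswami~\cite{Gur03} constructed binary linear codes of rate $\Omega(\eps^2/\log(1/\eps))$. Over an alphabet of size $2^t$, rate $\Omega(\eps^{1+1/t}/(t^2\log(1/\eps)))$ is known; see~\cite[Chapter~10]{Gur04}. Theorem~\ref{thm:main} obtains that rate over the binary alphabet, up to a factor of $2^{O(t)}$.

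The closest result to ours is due to Ben-Aroya, Doron and Ta-Shma~\cite{BDT20}. Using two-source extractors, they construct nonlinear binary codes of rate $\eps^{1+\gamma}$ and list size $\poly(\log(1/\eps))$. Their construction requires $\eps$ to be polynomially small in the block length, so the rate tends to zero, and it does not come with an efficient decoder. We treat constant $\eps$, by a different method, and neither result implies the other. In a different model, Chen, Cheraghchi and Shagrithaya~\cite{CCS25} construct constant-size \emph{ensembles} of binary codes of near-optimal rate, in which each erasure pattern is corrected by most members.

\paragraph{Work on list-decoding expander-based codes.}
The linear-time algorithms of~\cite{HW18,RWZ21} compute a short list at every vertex of an expander and then combine these lists. Our decoder has the same outline. For the combining step we use, as a black box, the codes of Srivastava and Tulsiani~\cite{ST25}, which are based on the construction of Alon, Edmonds and Luby~\cite{AEL95}. That construction transfers many properties of a constant-size random code to an explicit code~\cite{JMST25,JS25}, and our inner codes play a similar role. It enlarges the alphabet, however, which is what we need to avoid.

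\paragraph{Sources of our techniques.}
Adding bits along expander walks is the basis of Ta-Shma's $\eps$-balanced codes of rate $\eps^{2+o(1)}$~\cite{Ta17}. Adding codewords of different strengths, and decoding them in turn, is \emph{superposition coding}. It was introduced for broadcast channels by Cover~\cite{Cov72} and Bergmans~\cite{Ber73}, and Joseph and Barron~\cite{JB14} use it with exponentially decaying powers on the Gaussian channel. Those works concern random noise. As far as we know, using superposition to make expander walks withstand an adversary is new.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects the known results that we use, and Section~\ref{sec:construction} defines the code. Section~\ref{sec:alg} gives the algorithm \textsc{ListDecode}, together with a preliminary bound on the list size. Section~\ref{sec:final} proves the final bound and completes the proof of Theorem~\ref{thm:main}.

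\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$, and $[n]=\{1,\dots,n\}$. We write $\wt$ and $\dist$ for (unnormalized) Hamming weight and distance, and $u|_T$ for the restriction of $u$ to $T$. A random vector or function with values in $\F_2$ is \emph{$p$-biased} if its values are independent and each equals $1$ with probability $p$.

\begin{lemma}[Chernoff bounds, see \emph{e.g.}~\cite{DP09}]\label{lem:chernoff}
Let $X$ be a sum of independent random variables with values in $[0,1]$, and let $\mu=\mathbb{E}[X]$.
\begin{enumerate}
\item For $\theta>0$ we have $\Pr[X\ge\theta]\le(e\mu/\theta)^\theta$. This is at most $2^{-\theta}$ if $\theta\ge6\mu$.
\item For $0\le\mu_0\le\mu$ we have $\Pr[X\le\mu_0/2]\le e^{-\mu_0/8}$.
\end{enumerate}
\end{lemma}

\paragraph{Expander Graphs.}
Let $G$ be a $d$-regular graph on $[N]$, with adjacency eigenvalues $\lambda_1\ge\dots\ge\lambda_N$. Its \emph{expansion} is $\lambda=\max\{\lambda_2,|\lambda_N|\}$.

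\begin{theorem}[\cite{Alo21}]\label{thm:expanders}
For every even $d\ge4$ and every sufficiently large $N$, a $d$-regular graph on $[N]$ with expansion at most $2\sqrt{d-1}+1\le3\sqrt d$ can be constructed in deterministic time $\poly(N)$.
\end{theorem}

A \emph{$t$-walk} is a sequence $w=(w_1,\dots,w_t)$ of vertices in which consecutive vertices are adjacent. For each $j\in[t]$ and $v\in[N]$, exactly $d^{t-1}$ of the $t$-walks have $w_j=v$. We need the standard hitting property of walks.

\begin{lemma}[see \emph{e.g.}~\cite{HLW06}]\label{lem:walk}
Suppose that $\lambda/d\le\beta$, and let $B_1,\dots,B_t\subseteq[N]$ each have size at most $\beta N$. Then at most a $\beta(2\beta)^{t-1}$ fraction of the $t$-walks satisfy $w_j\in B_j$ for all $j\in[t]$.
\end{lemma}

\paragraph{List-Recoverable Codes.}
The rate of a code $\cC\subseteq\Sigma^N$ is $\log|\cC|/(N\log|\Sigma|)$. We say that a family of such codes is \emph{efficiently $(\kappa,\ell)$-list-recoverable} if the following holds. For any sets $\Lambda_1,\dots,\Lambda_N\subseteq\Sigma$ of size at most $\ell$, the number of codewords $x$ with $x_v\in\Lambda_v$ for at least $\kappa N$ positions $v$ is bounded independently of $N$. Moreover, these codewords can be found in randomized time $\tilde O(N)$ with high probability, and also in deterministic time $\poly(N)$.

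\begin{theorem}[{\cite[Section~4.2.3]{ST25}; see \cite[Appendix~D]{FRW26} for the deterministic algorithm}]\label{thm:ST}
Let $\rho,\zeta>0$ satisfy $\rho+\zeta<1$, and let $\ell\ge1$. There is an explicit infinite family of codes over a fixed finite alphabet that have rate at least $\rho$, have relative distance at least $1-\rho-\zeta$, and are efficiently $(\rho+\zeta,\ell)$-list-recoverable.
\end{theorem}

By grouping symbols together, we can make the alphabet as large as we wish.

\begin{lemma}\label{lem:outer}
Let $\kappa\in(0,1)$ and $\ell,m_0\ge1$. There are a finite alphabet $\Sigma$ with $\log|\Sigma|\ge m_0$ and an explicit infinite family of codes $\Cout\subseteq\Sigma^N$ of rate at least $\kappa/16$, so that two distinct codewords agree in at most $\kappa N$ positions, and the family is efficiently $(\kappa,\ell)$-list-recoverable.
\end{lemma}

Appendix~\ref{app:standard} contains the short proofs of Lemmas~\ref{lem:walk} and~\ref{lem:outer}.

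\section{The construction}\label{sec:construction}

For the rest of the paper, fix $\eps\in(0,1/2]$ and $t\ge1$.

\subsection{Choosing the parameters}\label{subsec:params}

Let $p_j:=2^{-8j}$ for $j\in[t]$, and set
\begin{gather*}
Q:=2^{9t+4},\qquad \eta:=\frac{\eps}{4t},\qquad \beta:=\frac{\eps^{1/t}}4,\\
L:=2Q\left\lceil\log\frac6\eta\right\rceil,\qquad M:=\left\lceil\frac{6Q}\eta\right\rceil,\qquad \delta:=2^{1-L/Q}.
\end{gather*}
Here $L$ will bound the list size, and $1/M$ is roughly the inner rate. These choices give
\begin{equation}\label{eq:facts}
\sum_{h>j}p_h\le\frac{p_j}{255},\qquad
\beta(2\beta)^{t-1}=2^{-t-1}\eps,\qquad
\frac{e\delta}\eta\le\frac6\eta\,2^{-L/Q}\le2^{-L/(2Q)}.
\end{equation}
Let $d$ be the smallest even integer that is at least $9/\beta^2$, and let $b:=d^{t-1}$. The sizes of the decoder's local lists will be bounded in terms of
\[
r_0:=6M\cdot2^b,\qquad r_j:=r_0\cdot r_{j-1}^{bt}\quad(j\in[t]),\qquad \ell:=t\cdot r_t.
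\]

All of these numbers depend only on $\eps$ and $t$. Only now do we choose the outer code. Let $\Cout\subseteq\Sigma^N$ be given by Lemma~\ref{lem:outer}, applied with $\kappa:=\beta/L$, with this $\ell$, and with $m_0:=b2^L$. Put
\[
m:=\log|\Sigma|,\qquad D:=\lceil Mm/b\rceil,\qquad n_0:=bD.
\]
Since $b\le m$, we have $Mm\le n_0\le2Mm$. Finally, for $N$ sufficiently large, let $G$ be the $d$-regular graph on $[N]$ from Theorem~\ref{thm:expanders}. It satisfies $\lambda/d\le3/\sqrt d\le\beta$.

\subsection{The inner codes}\label{subsec:inner}

For a tuple $\by=(y_1,\dots,y_L)\in\Sigma^L$ and a function $\xi:\Sigma\to\F_2$, we write $\xi(\by):=(\xi(y_1),\dots,\xi(y_L))$. Equal entries of $\by$ give equal entries of $\xi(\by)$.

\begin{definition}[Rare set]\label{def:rare}
A set $R\subseteq\F_2^L$ is \emph{$j$-rare for $\by$} if $\Pr[\xi(\by)\in R]\le\delta$, where $\xi:\Sigma\to\F_2$ is $p_j$-biased.
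\end{definition}

Layer $j$ has its own inner code $\phi_j$. Of the four properties below, (A) makes the encoding injective, (B) and (C) are used by the decoder, and (D) is used for the final list size.

\begin{lemma}\label{lem:inner}
For each $j\in[t]$ there is a map $\phi_j:\Sigma\to\F_2^{[b]\times[D]}$ with the following properties.
\begin{enumerate}[label=(\Alph*)]
\item Every $\phi_j(y)$ has weight at most $6p_jn_0$, and $\dist(\phi_j(y),\phi_j(y'))\ge p_jn_0/2$ whenever $y\ne y'$.
\item For every $T\subseteq[b]\times[D]$, fewer than $6M$ symbols $y$ satisfy $\wt(\phi_j(y)|_T)>6p_j|T|+2m$.
\item For every $T\subseteq[b]\times[D]$ with $|T|\ge16m/p_j$ and every $g\in\F_2^T$, fewer than $6M$ symbols $y$ satisfy $\dist(\phi_j(y)|_T,g)\le p_j|T|/2$.
\item Let $\by\in\Sigma^L$, and let $R_1,\dots,R_b$ each be $j$-rare for $\by$. Then fewer than $\eta n_0$ pairs $(a,i)\in[b]\times[D]$ satisfy
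$\big(\phi_j(y_1)_{(a,i)},\dots,\phi_j(y_L)_{(a,i)}\big)\in R_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=p_j$. Choose all the bits $\phi_j(y)_{(a,i)}$ independently, each equal to $1$ with probability $p$. We bound the probability that each property fails, using Lemma~\ref{lem:chernoff}.

For (A), note that $pn_0\ge2^{-8t}Mm\ge64m$. A given word is too heavy with probability at most $2^{-6pn_0}$. Two given words differ in each position with probability $2p(1-p)\ge p$, so they are too close with probability at most $e^{-pn_0/8}$. Thus (A) fails with probability at most $2^m2^{-384m}+2^{2m}e^{-8m}\le2^{-5m}$.

For (B), fix $T$. Each symbol satisfies the inequality with probability at most $2^{-2m}$, independently of the other symbols. So the probability that $6M$ symbols satisfy it is at most $(2^m2^{-2m})^{6M}=2^{-6Mm}$. There are $2^{n_0}\le2^{2Mm}$ sets $T$, so (B) fails with probability at most $2^{-4Mm}$.

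For (C), fix $T$ and $g$. Each bit of $\phi_j(y)|_T$ differs from the corresponding bit of $g$ with probability at least $p$. So each symbol satisfies the inequality with probability at most $e^{-p|T|/8}\le2^{-2m}$. There are at most $3^{n_0}\le2^{4Mm}$ pairs $(T,g)$, and as before (C) fails with probability at most $2^{-2Mm}$.

For (D), fix $\by$ and $R_1,\dots,R_b$. The $n_0$ events in question are independent, and each has probability at most $\delta$. By~\eqref{eq:facts} and the bound $\eta n_0\ge6Qm$, the probability that at least $\eta n_0$ of them occur is at most
\[
(e\delta/\eta)^{\eta n_0}\le2^{-L\eta n_0/(2Q)}\le2^{-3Lm}.
\]
There are $2^{Lm}$ choices of $\by$, and at most $2^{b2^L}\le2^m$ choices of $R_1,\dots,R_b$. So (D) fails with probability at most $2^{-Lm}$.

These four probabilities sum to less than $1$.
\end{proof}

The maps $\phi_j$ do not depend on $N$, so exhaustive search finds them in constant time.

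\subsection{Adding the layers}\label{subsec:code}

Let $\cW$ be the set of $t$-walks in $G$. The coordinates of our code are the pairs $(w,i)\in\cW\times[D]$, so its length is $n=NbD=Nn_0$. For $j\in[t]$ and $v\in[N]$, let
\[
\cW_{j,v}:=\{w\in\cW:w_j=v\}\qquad\text{and}\qquad K_{j,v}:=\cW_{j,v}\times[D].
\]
We call $K_{j,v}$ a \emph{block of layer $j$}. For each $j$, the $N$ blocks of layer $j$ partition the coordinates. We fix an order on the $b$ walks in each $\cW_{j,v}$, which identifies $K_{j,v}$ with $[b]\times[D]$. We write $\phi_j(y)_{(w,i)}$ for the bit of $\phi_j(y)$ that corresponds to $(w,i)\in K_{j,w_j}$, and similarly $\phi_j(y)|_T$ for $T\subseteq K_{j,v}$.

\begin{definition}[The code]\label{def:code}
For $x\in\Cout$ and $j\in[t]$, the \emph{$j$'th layer} $E_j(x)\in\F_2^{\cW\times[D]}$ is given by $E_j(x)_{(w,i)}:=\phi_j(x_{w_j})_{(w,i)}$. We define
\[
\Enc(x):=E_1(x)+\dots+E_t(x)\qquad\text{and}\qquad\cC:=\{\Enc(x):x\in\Cout\},
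\]
where addition is over $\F_2$.
\end{definition}

Given $G$ and $x$, the word $\Enc(x)$ can be computed in time $O(n)$.

\begin{lemma}\label{lem:rate}
The map $\Enc$ is injective, and $\cC$ is explicit and has rate at least $\beta/(32LM)$.
\end{lemma}

\begin{proof}
Distinct $x,x'\in\Cout$ differ in at least $N/2$ positions. By (A), $E_1(x)$ and $E_1(x')$ are therefore at distance at least $p_1n/4$. By (A) and~\eqref{eq:facts}, the remaining layers of $x$ and $x'$ have total weight at most $12p_1n/255<p_1n/4$. Hence $\Enc(x)\ne\Enc(x')$. The code is explicit because $\Cout$ and $G$ are. Finally, $\log|\cC|\ge\kappa mN/16$ and $n\le2MmN$, so the rate is at least $\kappa/(32M)$.
\end{proof}

\section{The algorithm and a preliminary list size}\label{sec:alg}

We first prove a version of Theorem~\ref{thm:main} in which the list size is an unspecified constant.

\begin{theorem}\label{thm:alg}
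Given $z$ with at most $(1-\eps)n$ erasures, the algorithm \textsc{ListDecode} returns $\List_\cC(z)$. It makes one call to the list-recovery algorithm for $\Cout$, and otherwise runs in deterministic time $O(n)$. In particular, $|\List_\cC(z)|$ is bounded independently of $n$.
\end{theorem}

The algorithm appears in Figure~\ref{fig:alg}, and the next three subsections explain its steps. Let $S$ be the set of unerased coordinates of $z$, so that $|S|\ge\eps n$. For a set of walks $F\subseteq\cW$, we write
\[
S[F]:=S\cap(F\times[D]).
\]

\begin{figure}[t]
\centering
\fbox{\begin{minipage}{.92\textwidth}
\vspace{.2cm}
\textbf{Algorithm:} \textsc{ListDecode}

\textbf{Inputs:} The graph $G$, the maps $\phi_1,\dots,\phi_t$, and $z\in(\F_2\cup\{\bot\})^{\cW\times[D]}$.

\textbf{Output:} The list $\List_\cC(z)$.

\begin{enumerate}
\item For every $j\in[t]$ and $v\in[N]$, compute the set $H_{j,v}$ of dense symbols in~\eqref{eq:H}.
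\item For $j=1,\dots,t$ in this order, and for every $v\in[N]$, compute the local list $\Lambda_{j,v}$ of Definition~\ref{def:local}.
\item Run the $(\kappa,\ell)$-list-recovery algorithm for $\Cout$ on the sets $\Lambda_v:=\bigcup_{j\in[t]}\Lambda_{j,v}$.
\item For each $x$ that it returns, output $\Enc(x)$ if this word agrees with $z$ on $S$.
\end{enumerate}
\vspace{.1cm}
\end{minipage}}
\caption{\textsc{ListDecode}. Steps 1 and 2 are done by exhaustive search, in constant time per block.}
\label{fig:alg}
\end{figure}

\subsection{Finding the dense symbols}\label{subsec:dense}

The first step finds the symbols that would create too much noise on the unerased coordinates. For $j\in[t]$ and $v\in[N]$, let
\begin{equation}\label{eq:H}
H_{j,v}:=\left\{y\in\Sigma:\wt\big(\phi_j(y)|_{S[F]}\big)>6p_j|S[F]|+2m\ \text{ for some }F\subseteq\cW_{j,v}\right\}.
\end{equation}
There are $2^b$ choices of $F$, so (B) gives $|H_{j,v}|\le2^b(6M-1)<r_0$.

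\subsection{List decoding the blocks}\label{subsec:local}

To decode a block of layer $j$, we try every way of subtracting candidates for the earlier layers and dense symbols for the later layers. We use a dummy symbol $*$, with $\phi_h(*):=0$ for all $h$, to mean that nothing is subtracted.

\begin{definition}[Local list]\label{def:local}
Suppose that $\Lambda_{h,v'}$ has been defined for all $h<j$ and all $v'$. A \emph{guess} at $(j,v)$ consists of a set $F\subseteq\cW_{j,v}$ with $|S[F]|\ge16m/p_j$ and, for each $w\in F$ and each $h\in[t]\setminus\{j\}$, a symbol
\[
y_{w,h}\in\begin{cases}\Lambda_{h,w_h}&\text{if }h<j,\\ H_{h,w_h}\cup\{*\}&\text{if }h>j.\end{cases}
\]
The \emph{residual} of the guess is the word $g\in\F_2^{S[F]}$ given by
\[
g_{(w,i)}:=z_{(w,i)}+\sum_{h\ne j}\phi_h(y_{w,h})_{(w,i)}.
\]
The \emph{local list} $\Lambda_{j,v}$ is the set of $y\in\Sigma$ such that $\dist(\phi_j(y)|_{S[F]},g)\le p_j|S[F]|/2$ for some guess at $(j,v)$.
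\end{definition}

\begin{lemma}\label{lem:localsize}
For all $j$ and $v$, we have $|\Lambda_{j,v}|\le r_j$. Hence $|\Lambda_v|\le\ell$.
\end{lemma}

\begin{proof}
We use induction on $j$. Since $r_0\le r_1\le\dots\le r_t$, each $y_{w,h}$ has at most $r_{j-1}$ possible values. So there are at most $2^br_{j-1}^{bt}$ guesses at $(j,v)$. By (C), each of them contributes fewer than $6M$ symbols.
\end{proof}

\subsection{Recovering the outer codeword}\label{subsec:recover}

Fix $x\in\Cout$ such that $\Enc(x)$ agrees with $z$ on $S$. We must show that many local lists contain the right symbol. For $j\in[t]$, define
\[
A_j:=\{v\in[N]:x_v\in\Lambda_{j,v}\},\qquad
F_j:=\{w\in\cW:w_h\in A_h\text{ for all }h\le j\},\qquad
S_j:=S[F_j].
\]
Also let $F_0:=\cW$ and $S_0:=S$. Thus $S_j$ consists of the unerased coordinates at which the first $j$ layers have been decoded successfully. The next lemma shows that these sets do not shrink too fast.

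\begin{lemma}\label{lem:progress}
For $0\le j\le t$, we have $|S_j|\ge2^{-j}\eps n$.
\end{lemma}

The proof tracks the part of each layer that the decoder cannot subtract in advance. For $h\in[t]$, let $\nu_h\in\F_2^{\cW\times[D]}$ be equal to $E_h(x)$ on the blocks $K_{h,v}$ with $x_v\notin H_{h,v}$, and zero on the other blocks of layer $h$.

\begin{proof}[Proof of Lemma~\ref{lem:progress}]
The case $j=0$ is our assumption on $z$. Let $j\ge1$, and assume the bound for $j-1$. Put
\[
\nu:=\sum_{h>j}\nu_h\qquad\text{and}\qquad T_v:=S_{j-1}\cap K_{j,v}.
\]
The set $S_{j-1}\setminus S_j$ is the disjoint union of the sets $T_v$ with $v\notin A_j$. Applying Claim~\ref{clm:fail} below, and then Claim~\ref{clm:noise} and~\eqref{eq:facts}, we get
\begin{align*}
|S_{j-1}|-|S_j|
&\le\frac{16mN}{p_j}+\frac2{p_j}\,\wt\big(\nu|_{S_{j-1}}\big)\\
&\le\frac{16mN}{p_j}+\frac2{p_j}\left(\frac{6p_j}{255}|S_{j-1}|+2tmN\right)
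\le\frac{|S_{j-1}|}4+\frac{20tmN}{p_t}.
\end{align*}
Since $mN\le n/M\le\eps n/(24tQ)$, the last term is at most $2^{8t}\eps n/Q=2^{-t-4}\eps n$. By the induction hypothesis, this is at most $|S_{j-1}|/4$. Hence $|S_j|\ge|S_{j-1}|/2$.
\end{proof}

\begin{claim}\label{clm:fail}
If $v\notin A_j$, then $|T_v|<16m/p_j$ or $\wt(\nu|_{T_v})>p_j|T_v|/2$.
\end{claim}

\begin{proof}
Suppose that neither inequality holds. Let $F:=F_{j-1}\cap\cW_{j,v}$, so that $S[F]=T_v$. For $w\in F$ and $h<j$, set $y_{w,h}:=x_{w_h}$. This symbol lies in $\Lambda_{h,w_h}$ because $w\in F_{j-1}$. For $h>j$, set $y_{w,h}:=x_{w_h}$ if $x_{w_h}\in H_{h,w_h}$, and $y_{w,h}:=*$ otherwise. This is a guess at $(j,v)$. Since $z=\sum_hE_h(x)$ on $T_v$, its residual is $\phi_j(x_v)|_{T_v}+\nu|_{T_v}$. The residual is within distance $p_j|T_v|/2$ of $\phi_j(x_v)|_{T_v}$, so $x_v\in\Lambda_{j,v}$. This contradicts $v\notin A_j$.
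\end{proof}

\begin{claim}\label{clm:noise}
For every $h\in[t]$ and $F\subseteq\cW$, we have $\wt(\nu_h|_{S[F]})\le6p_h|S[F]|+2mN$.
\end{claim}

\begin{proof}
The sets $S[F\cap\cW_{h,v}]$, for $v\in[N]$, partition $S[F]$. If $x_v\in H_{h,v}$, then $\nu_h$ vanishes on the $v$'th set. Otherwise, by~\eqref{eq:H}, its weight there is at most $6p_h|S[F\cap\cW_{h,v}]|+2m$. Now sum over $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
By Lemma~\ref{lem:progress}, $F_t$ contains at least a $2^{-t}\eps$ fraction of the walks. By~\eqref{eq:facts}, this fraction is larger than $\beta(2\beta)^{t-1}$. So Lemma~\ref{lem:walk} implies that $|A_j|>\beta N\ge\kappa N$ for some $j$. Thus $x_v\in\Lambda_v$ for at least $\kappa N$ positions $v$. By Lemma~\ref{lem:localsize}, the sets $\Lambda_v$ are a valid input for Step~3, so that step returns $x$, and Step~4 outputs $\Enc(x)$. Conversely, Step~4 outputs only members of $\List_\cC(z)$.

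Each set in Steps~1 and~2 is determined by a constant amount of data, so these steps take time $O(n)$. Step~3 returns $O(1)$ codewords, so Step~4 also takes time $O(n)$.
\end{proof}

\section{Final list size}\label{sec:final}

The list size given by Theorem~\ref{thm:alg} is a very large function of $\eps$ and $t$. We now show that the list is in fact short. The code and the algorithm are unchanged.

\begin{theorem}\label{thm:list}
Any $L$ distinct codewords of $\cC$ are all equal on at most $\eps n/2$ coordinates.
\end{theorem}

This completes the proof of Theorem~\ref{thm:main}. Indeed, we have $L=2^{O(t)}\log(1/\eps)$ and $M=2^{O(t)}/\eps$. So Lemma~\ref{lem:rate} gives the claimed rate, Theorem~\ref{thm:list} gives the claimed list size, and Theorem~\ref{thm:alg} gives the decoder.

To prove Theorem~\ref{thm:list}, we show that if $L$ codewords are all equal at a typical coordinate, then a \emph{single} layer shows a rare pattern there. Property (D) then bounds the number of such coordinates, one layer at a time.

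\subsection{Sparse vectors are far from subspaces}\label{subsec:subspace}

We need a robust form of the fact that a random vector is unlikely to lie in a given subspace of large codimension. The first step of the proof is the conditioning argument of Odlyzko~\cite{Odl88}.

\begin{lemma}\label{lem:subspace}
Let $0<p\le2^{-8}$, let $V\subseteq\F_2^s$ be a linear subspace of dimension at most $s/2$, and let $u\in\F_2^s$ be $p$-biased. Then
\[
\Pr\big[\dist(u,V)\le ps/16\big]\le2\cdot2^{-ps/16}.
\]
\end{lemma}

\begin{proof}
Choose $J\subseteq[s]$ so that restriction to $J$ is a bijection from $V$ to $\F_2^J$, and let $J':=[s]\setminus J$. Then $|J'|\ge s/2$. Condition on $u|_J$.

For every real $\theta\in(0,s]$, at most $(es/\theta)^\theta$ vectors in $\F_2^s$ have weight at most $\theta$. So the vectors within distance $ps/16$ of $V$ form at most $(16e/p)^{ps/16}$ cosets of $V$. Each coset contains exactly one vector with the given restriction to $J$. Hence the event in the lemma says that $u|_{J'}$ lies in a fixed set $Y$ with $|Y|\le(16e/p)^{ps/16}$.

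By Lemma~\ref{lem:chernoff}, the probability that $\wt(u|_{J'})\le ps/4$ is at most $e^{-ps/16}\le2^{-ps/16}$. Each member of $Y$ of larger weight has probability at most $p^{ps/4}$. So these members have total probability at most $(16ep^3)^{ps/16}\le2^{-ps/16}$.
\end{proof}

\subsection{Ruling out cancellation}\label{subsec:cancel}

Call a tuple $\by\in\Sigma^L$ \emph{rich} if it has at least $L/2$ distinct entries. The next lemma is the heart of the argument. The functions $\xi_1,\dots,\xi_t$ in it are arbitrary, and in particular no independence between the layers is assumed.

\begin{lemma}\label{lem:cancel}
Let $\by^{(1)},\dots,\by^{(t)}\in\Sigma^L$, and suppose that at least one of these tuples is rich. Then there are sets $R_1,\dots,R_t\subseteq\F_2^L$ so that the following hold.
\begin{enumerate}
\item For every $h\in[t]$, the set $R_h$ is $h$-rare for $\by^{(h)}$.
\item Let $\xi_1,\dots,\xi_t:\Sigma\to\F_2$ be any functions such that $\sum_h\xi_h(\by^{(h)})$ is a constant vector. Then $\xi_h(\by^{(h)})\in R_h$ for some $h\in[t]$.
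\end{enumerate}
\end{lemma}

\begin{proof}
Let $s_h$ be the number of distinct entries of $\by^{(h)}$, and let $\tau_h:=16^{h-t}L/2$. Let $j$ be the least index with $s_j\ge\tau_j$. It exists because some tuple is rich. Write $s:=s_j$, and choose a set $U\subseteq[L]$ of size $s$ on which the entries of $\by^{(j)}$ are distinct. For $j\le h\le t$, we have
\begin{equation}\label{eq:large}
32^{j-h}p_js\ \ge\ 2^{5j-5t}\cdot2^{-8j}\cdot2^{4j-4t-1}L\ =\ 2^{j-1-9t}L\ \ge\ 16L/Q.
\end{equation}
In particular, $s\ge16$.

For each $h\ne j$, partition $U$ into \emph{$h$-classes}, where two indices are in the same class if $\by^{(h)}$ has the same entry at both. For $h>j$, call an $h$-class \emph{large} if it has more than $16^{h-j}$ elements, and let $U_h$ be the union of the $h$-classes that are not large. Let $V\subseteq\F_2^U$ be spanned by
\begin{itemize}
\item the all-ones vector,
\item the indicator vectors of all $h$-classes, for $h<j$, and
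\item the indicator vectors of the large $h$-classes, for $h>j$.
\end{itemize}
For $h<j$, there are at most $s_h<\tau_h=16^{h-j}\tau_j\le16^{h-j}s$ classes. For $h>j$, there are at most $16^{j-h}s$ large classes. Therefore
\[
\dim V\le1+\frac s{15}+\frac s{15}\le\frac s2.
\]
For $h>j$, put $\theta_h:=2^{j-h}p_js/16$. We define
\[
R_h:=\begin{cases}
\emptyset&\text{if }h<j,\\
\{u\in\F_2^L:\dist(u|_U,V)\le p_js/16\}&\text{if }h=j,\\
\{u\in\F_2^L:\wt(u|_{U_h})>\theta_h\}&\text{if }h>j.
\end{cases}
\]

For the first item, there is nothing to prove when $h<j$. If $\xi$ is $p_j$-biased, then $\xi(\by^{(j)})|_U$ is a $p_j$-biased vector, by the choice of $U$. So Lemma~\ref{lem:subspace} and~\eqref{eq:large} give
\[
\Pr\big[\xi(\by^{(j)})\in R_j\big]\le2\cdot2^{-p_js/16}\le2\cdot2^{-L/Q}=\delta.
\]
Now let $h>j$, and let $\xi$ be $p_h$-biased. The weight of $\xi(\by^{(h)})|_{U_h}$ is a sum of independent random variables with values in $[0,16^{h-j}]$, one for each $h$-class in $U_h$. Its mean is at most $p_hs=256^{j-h}p_js$. This is at most $\theta_h/6$, because $128^{h-j}\ge96$. We divide by $16^{h-j}$ and apply Lemma~\ref{lem:chernoff} and~\eqref{eq:large} to get
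\[
\Pr\big[\xi(\by^{(h)})\in R_h\big]\le2^{-\theta_h/16^{h-j}}=2^{-32^{j-h}p_js/16}\le2^{-L/Q}\le\delta.
\]

For the second item, suppose that $\xi_h(\by^{(h)})\notin R_h$ for every $h>j$, and write $u_h:=\xi_h(\by^{(h)})|_U$. For $h\ne j$, the vector $u_h$ is constant on each $h$-class. Thus $u_h\in V$ for $h<j$. For $h>j$, setting the entries in $U_h$ to zero turns $u_h$ into a member of $V$, so $\dist(u_h,V)\le\theta_h$. Finally, $\sum_hu_h$ is a constant vector, so it lies in $V$. It follows that
\[
\dist(u_j,V)\le\sum_{h>j}\theta_h\le p_js/16,
\]
which means that $\xi_j(\by^{(j)})\in R_j$.
\end{proof}

\subsection{Counting the common coordinates}\label{subsec:count}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Let $x^{(1)},\dots,x^{(L)}\in\Cout$ be distinct. For $v\in[N]$, let $\by_v:=(x^{(1)}_v,\dots,x^{(L)}_v)$, and let $B$ be the set of $v$ for which $\by_v$ is not rich. At each $v\in B$, more than $L/2$ pairs of these outer codewords agree. Each pair agrees in at most $\kappa N$ positions, so
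\[
|B|\le\frac{\binom L2\kappa N}{L/2}\le L\kappa N=\beta N.
\]
Call a walk \emph{bad} if all of its vertices are in $B$. By Lemma~\ref{lem:walk} and~\eqref{eq:facts}, at most a $2^{-t-1}\eps\le\eps/4$ fraction of the walks are bad.

For each walk $w$ that is not bad, apply Lemma~\ref{lem:cancel} to $\by_{w_1},\dots,\by_{w_t}$ to obtain sets $R_{w,1},\dots,R_{w,t}$. For each bad walk, let these sets be empty. In both cases, $R_{w,j}$ is $j$-rare for $\by_{w_j}$.

For a coordinate $(w,i)$ and a layer $j$, define $\xi_{j,w,i}:\Sigma\to\F_2$ by $\xi_{j,w,i}(y):=\phi_j(y)_{(w,i)}$. Call the coordinate \emph{$j$-exceptional} if $\xi_{j,w,i}(\by_{w_j})\in R_{w,j}$. Fix $j$ and $v$, and apply (D) to the tuple $\by_v$ and the $b$ sets $R_{w,j}$ with $w\in\cW_{j,v}$. This shows that the block $K_{j,v}$ has fewer than $\eta n_0$ coordinates that are $j$-exceptional. Summing over $v$, fewer than $\eta n$ coordinates are $j$-exceptional in total.

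By Definition~\ref{def:code}, we have
\[
\Big(\Enc(x^{(1)})_{(w,i)},\dots,\Enc(x^{(L)})_{(w,i)}\Big)=\sum_{j=1}^t\xi_{j,w,i}(\by_{w_j}).
\]
If this vector is constant, then by Lemma~\ref{lem:cancel}, either $w$ is bad or $(w,i)$ is $j$-exceptional for some $j$. So the number of coordinates at which it is constant is at most $\eps n/4+t\eta n=\eps n/2$.
\end{proof}

\appendix
\section{Expander walks and outer codes}\label{app:standard}

The two lemmas proved here are routine. We give the arguments so that the constants can be checked.

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Let $A$ be the adjacency matrix of $G$ divided by $d$, and let $J$ be the $N\times N$ matrix with all entries $1/N$. In operator norm, $\|A-J\|\le\lambda/d\le\beta$. Let $P_j$ be the diagonal projection onto the coordinates in $B_j$. Then $\|P_{j+1}JP_j\|=\sqrt{|B_j||B_{j+1}|}/N\le\beta$, and so $\|P_{j+1}AP_j\|\le2\beta$. The fraction of walks with $w_j\in B_j$ for all $j$ is
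\[
\frac1N\,\mathbf 1_{B_t}^{\mathsf T}(P_tAP_{t-1})\cdots(P_2AP_1)\mathbf 1_{B_1}
\le\frac{\sqrt{|B_1||B_t|}}N\,(2\beta)^{t-1}\le\beta(2\beta)^{t-1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:outer}]
Apply Theorem~\ref{thm:ST} with $\rho=\zeta=\kappa/8$ to obtain codes $\cC_0\subseteq\Sigma_0^{N_0}$. Choose an integer $g$ with $g\log|\Sigma_0|\ge m_0$, and let $\Sigma:=\Sigma_0^g$ and $N:=\lceil N_0/g\rceil$. Pad each codeword with fewer than $g$ copies of a fixed symbol so that its length is $gN$, and group consecutive symbols into $N$ symbols of $\Sigma$. Call the resulting code $\Cout$. We keep only the members of the family with $N\ge2/\kappa$.

The rate of $\Cout$ is at least $(\kappa/8)N_0/(gN)\ge\kappa/16$. If two distinct codewords of $\Cout$ agree in $a$ positions, then the original codewords agree in at least $(a-1)g$ positions. So $(a-1)g\le\kappa N_0/4$, which gives $a\le\kappa N/4+1\le\kappa N$.

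For list-recovery, project each set $\Lambda_v$ onto its $g$ coordinates. This gives a set of size at most $\ell$ at every position of $\cC_0$. If $x_v\in\Lambda_v$ for at least $\kappa N$ positions $v$, then the original codeword lies in the projected sets in at least $(\kappa N-1)g\ge\kappa N_0/4$ positions. So the list-recovery algorithm for $\cC_0$ finds it. We then discard the outputs that meet too few of the sets $\Lambda_v$.
\end{proof}

\end{document}
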